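\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{Mat}}

\title[Multidimensional continued fractions of algebraic numbers]{On the complexity of multidimensional continued fractions of algebraic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the best simultaneous approximations to a basis of a $\Q$-vector space of real algebraic numbers have superlinear complexity, unless this space is a field. This extends to all dimensions Bugeaud's theorem on continued fractions. We also obtain a gap theorem for algebraic trajectories of diagonal flows, and the transcendence of pairs whose Jacobi--Perron expansion is a characteristic Sturmian word.
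\end{abstract}

\maketitle

\section{Introduction}

Beyond degree two, the continued fraction of an algebraic number is poorly understood. It is expected to resemble that of a random number, yet nobody can decide whether the partial quotients of $\sqrt[3]{2}$ are bounded. One may still hope to show that they obey no simple rule. A convenient measure of simplicity for an infinite word $\mathbf a$ is its \emph{complexity} $p(\mathbf a,n)$, the number of its distinct blocks of length $n$.

The transcendence of the Thue--Morse continued fraction was proved by Queff\'elec \cite{Qu}, and that of Sturmian continued fractions by Allouche, Davison, Queff\'elec and Zamboni \cite{ADQZ}. After the work of Adamczewski and Bugeaud \cite{AB}, this line of research led to the following result of Bugeaud \cite{Bu} (see \cite{St} for recent quantitative refinements).

\medskip
\noindent{\bf\itshape Theorem B.} --- {\it If $\mathbf a$ is the sequence of partial quotients of a real algebraic number of degree at least three, then $p(\mathbf a,n)/n$ tends to infinity.}
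\medskip

Much less is known about the simultaneous approximation of several algebraic numbers. The transcendence criteria of Accossato, Murru and Romeo \cite{AMR} concern Jacobi--Perron expansions of Liouville type or of quasi-periodic type. We know of no analogue of Theorem B for any multidimensional expansion.

There are many competing algorithms in higher dimension, but the sequence of best approximations is intrinsic \cite{La,Ch}. Fix a norm on $\R^d$ and a vector $\theta=(\theta_1,\dots,\theta_d)$ such that $1,\theta_1,\dots,\theta_d$ are linearly independent over $\Q$. Set $q_0=1$, and let $q_{k+1}$ be the least integer $q>q_k$ for which $q\theta$ is closer to $\Z^d$ than $q_k\theta$ is. Choose $p_k\in\Z^d$ nearest to $q_k\theta$, and put
$$
x_k=(q_k,p_k)\in\Z^{d+1},\qquad a_k=\lfloor q_{k+1}/q_k\rfloor .
$$
Call two indices $i$ and $j$ \emph{$n$-similar} if there is $\gamma\in\GL_{d+1}(\Z)$ such that
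$$
\gamma x_{i+u}=x_{j+u}\quad\text{and}\quad a_{i+u}=a_{j+u}\qquad(0\le u<n).
$$
The \emph{complexity} $p(\theta,n)$ is the number, possibly infinite, of classes for this relation. When $d=1$, it differs by a bounded amount from the complexity of the continued fraction. Our main result is the extension of Theorem B to all dimensions.

\begin{theo}\label{main}
Let $1,\theta_1,\dots,\theta_d$ be real algebraic numbers, linearly independent over $\Q$. If $\Q+\Q\theta_1+\dots+\Q\theta_d$ is not a field, then, whatever the norm,
$$
\lim_{n\to\infty}\frac{p(\theta,n)}{n}=+\infty .
$$
\end{theo}

Fields have to be excluded: for a suitable norm, the best approximations to a basis of the Tribonacci field follow a linear recurrence \cite{CHM}. The theorem applies to $(\sqrt2,\sqrt3)$, and to $(\alpha,\dots,\alpha^d)$ for every real algebraic $\alpha$ of degree at least $d+2$.

\begin{coro}\label{auto}
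Let $\theta$ be as in Theorem \ref{main}, and let $B_k\in\GL_{d+1}(\Z)$ be any matrix with first column $x_k$. Then the word $(a_k,B_k^{-1}B_{k+1})_{k\ge0}$ is neither automatic nor Sturmian.
\end{coro}

The proof rests on a closing lemma (Proposition \ref{closing}), deduced from the Schmidt Subspace Theorem: an integer matrix that brings an algebraic flag back close to itself, at any exponential rate, fixes this flag. The lemma also applies to systems of linear forms with arbitrary weights. Let $w_1\ge\dots\ge w_m$ be real numbers with sum zero, and set
$$
D_t=\mathrm{diag}(e^{w_1t},\dots,e^{w_mt}).
$$
For $g\in\GL_m(\R)$, consider the trajectory of lattices $D_tg\Z^m$, $t\ge0$. By Dani's correspondence \cite{Da}, the approximation of $\theta$ is the case
\begin{equation}\label{dani}
m=d+1,\qquad w=(1/d,\dots,1/d,-1),\qquad g(q,p)=(p-q\theta,\,q).
\end{equation}
Fix a compact neighbourhood $\Omega$ of the identity in $\GL_m(\R)$. Two times $s,t$ are \emph{$T$-close} if, for some $\gamma\in\GL_m(\Z)$,
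$$
D_{t+u}\,g\gamma g^{-1}D_{-s-u}\in\Omega\qquad(0\le u\le T).
$$
The Bowen complexity $N(T)$ is the least number, possibly infinite, of sets of pairwise $T$-close times needed to cover $[0,\infty)$.

\begin{theo}\label{flow}
If $g$ has real algebraic entries, then either $N(T)$ is bounded or $N(T)/T$ tends to infinity. In the case \eqref{dani}, $N(T)$ is bounded if and only if $\Q+\Q\theta_1+\dots+\Q\theta_d$ is a field.
\end{theo}

We next consider general unimodular algorithms. Let $\mathbf A=A_1A_2\cdots$ be a word over a finite subset of $\GL_m(\Z)$, and let $M_k=A_1\cdots A_k$. We call $\mathbf A$ \emph{regular} if $k^{-1}\log\|\wedge^rM_k\|$ converges for every $r$. All linearly recurrent words are regular \cite{Le}. The \emph{Oseledets flag} $F$ of $\mathbf A$ consists of the subspaces
$$
\{v\in\R^m:\ \limsup\nolimits_{k} k^{-1}\log\|M_k^{-1}v\|\le\lambda\},\qquad\lambda\in\R .
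$$

\begin{theo}\label{flag}
Let $\mathbf A$ be regular, with $\liminf p(\mathbf A,n)/n<\infty$. If all members of $F$ are spanned by algebraic vectors, then $M_i^{-1}F=M_j^{-1}F$ for some $i<j$.
\end{theo}

For the two-dimensional Jacobi--Perron algorithm, a stronger repetition allows us to reach the expanded vector itself. Let $0<\alpha<\beta$ and $\beta>1$. Starting from $(\alpha_1,\beta_1)=(\alpha,\beta)$, one sets
$$
b_k=\lfloor\alpha_k\rfloor,\quad c_k=\lfloor\beta_k\rfloor,\quad
\alpha_{k+1}=\frac{\beta_k-c_k}{\alpha_k-b_k},\quad \beta_{k+1}=\frac1{\alpha_k-b_k}.
$$
The \emph{expansion} of $(\alpha,\beta)$ is the word $(b_k,c_k)_{k\ge1}$. It is infinite exactly when $1,\alpha,\beta$ are linearly independent over $\Q$ \cite{Pe}. As in \cite{BHZ}, the \emph{initial critical exponent} of a word is the supremum of the $\rho$ such that, for infinitely many $k$, its prefix of length $\lceil\rho k\rceil$ has period $k$.

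\begin{theo}\label{jp}
Suppose that the expansion of $(\alpha,\beta)$ is an infinite aperiodic word over a finite alphabet, in which every block has a frequency. If its initial critical exponent exceeds $5/2$, then $\alpha$ or $\beta$ is transcendental.
\end{theo}

\begin{coro}\label{sturm}
If the expansion of $(\alpha,\beta)$ is a characteristic Sturmian word, for instance the Fibonacci word on the letters $(0,1)$ and $(0,2)$, then $\alpha$ or $\beta$ is transcendental.
\end{coro}

\section{Returns of algebraic flags}

We start by recalling the Subspace Theorem \cite[Chapter VI]{Sc}.

\medskip
\noindent{\bf\itshape Theorem S.} --- {\it Let $L_1,\dots,L_r$ be linearly independent linear forms in $r\ge2$ variables with real algebraic coefficients, and let $\delta>0$. The nonzero $x\in\Z^r$ with $|L_1(x)\cdots L_r(x)|\le\|x\|^{-\delta}$ lie in finitely many proper subspaces of $\Q^r$.}
\medskip

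Given a sequence of nonzero integer matrices $\gamma_n$, choose a subspace $U$ of $\Mat_m(\Q)$ of least dimension among those containing $\gamma_n$ for infinitely many $n$, and discard the other terms. We call $U$ a \emph{minimal subspace} for the sequence.

\begin{lemm}\label{minimal}
Let $r=\dim U$, and suppose that $\|\gamma_n\|\le H_n^{O(1)}$ with $H_n\to\infty$. Let $L_1,\dots,L_r$ be linear forms with real algebraic coefficients that are independent on $U\otimes\R$. Then there is no $c>0$ such that $|L_1(\gamma_n)\cdots L_r(\gamma_n)|=O(H_n^{-c})$.
\end{lemm}

\begin{proof}
If $r=1$, then $|L_1(\gamma_n)|$ is bounded away from zero. If $r\ge2$, such a bound and Theorem S, applied in the lattice $U\cap\Mat_m(\Z)$, would put infinitely many $\gamma_n$ in a proper subspace of $U$.
\end{proof}

Let $e_1,\dots,e_m$ be the standard basis. The \emph{flag of $g$} consists of the subspaces $g^{-1}\mathrm{span}\{e_j:w_j\le\lambda\}$, $\lambda\in\R$. Thus $\gamma$ preserves this flag exactly when $h=g\gamma g^{-1}$ is \emph{block triangular}, by which we mean that $h_{ij}=0$ whenever $w_i>w_j$.

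We call $g$ \emph{tempered} if there are matrices $M_t\in\GL_m(\Z)$ such that, for every $\delta>0$,
$$
\|D_tgM_t\|=O_\delta(e^{\delta t})\qquad(t\ge0).
$$
Since $|\det D_tgM_t|$ is constant, the inverses then satisfy the same estimate.

\begin{prop}\label{closing}
Let $g$ be tempered, with real algebraic entries. Let $\varepsilon>0$, $T_n\to\infty$ and $0\le s_n\le t_n\le T_n$. Suppose that $\gamma_n\in\GL_m(\Z)$ satisfies
\begin{equation}\label{return}
\|D_{t_n+u}\,g\gamma_ng^{-1}D_{-s_n-u}\|\le e^{o(T_n)}\qquad(0\le u\le\varepsilon T_n).
\end{equation}
Then $\gamma_n$ preserves the flag of $g$ for all large $n$.
\end{prop}

Each entry in \eqref{return} is monotone in $u$, so it is enough to check the bound at the two ends of an interval containing $[0,\varepsilon T_n]$.

\begin{proof}
For a matrix $X$, let $h_{ij}(X)$ be the $(i,j)$ entry of $gXg^{-1}$. The $h_{ij}$ are $m^2$ independent linear forms with algebraic coefficients.

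We first assume that $w_1>w_2$, and show that $h_{1l}(\gamma_n)=0$ for $l>1$ and large $n$. If this fails, we may fix $l>1$ and pass to a subsequence on which $h_{1l}(\gamma_n)\ne0$, the terms lie in a minimal subspace $U$ of dimension $r$, and the limits
$$
\tau=\lim t_n/T_n+\varepsilon/2,\qquad\sigma=\lim s_n/T_n+\varepsilon/2
$$
exist. Note that $\tau\ge\sigma>0$. Put $\kappa(i,j)=w_i\tau-w_j\sigma$. The cases $u=0$ and $u=\varepsilon T_n$ of \eqref{return} give
\begin{equation}\label{entry}
\log|h_{ij}(\gamma_n)|\le\Bigl(-\kappa(i,j)-\frac\varepsilon2|w_i-w_j|+o(1)\Bigr)T_n .
\end{equation}
In particular $\|\gamma_n\|\le e^{O(T_n)}$.

Call a set $B$ of $r$ pairs a \emph{base} if the forms $h_{ij}$, $(i,j)\in B$, are independent on $U\otimes\R$. Choose a base $B$ for which $\kappa(B)=\sum_{(i,j)\in B}\kappa(i,j)$ is maximal. We claim that
\begin{equation}\label{positive}
\kappa(B)\ge0 .
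\end{equation}
Indeed, let $X_1,\dots,X_r$ be a basis of $U\cap\Mat_m(\Z)$. For large $T$, put $t=\tau T$, $s=\sigma T$ and
$$
Y_k=D_tgX_kg^{-1}D_{-s}=(D_tgM_t)\,(M_t^{-1}X_kM_s)\,(D_sgM_s)^{-1}.
$$
The middle factors are $r$ independent integer matrices, so their exterior product in $\wedge^r\R^{m^2}$ has norm at least one. The outer factors and their inverses have norm at most $e^{o(T)}$. Hence $\|Y_1\wedge\dots\wedge Y_r\|\ge e^{-o(T)}$. On the other hand, the coordinate of $Y_1\wedge\dots\wedge Y_r$ indexed by a set $B'$ of $r$ pairs is $\Delta_{B'}e^{\kappa(B')T}$, where $\Delta_{B'}$ is independent of $T$ and vanishes unless $B'$ is a base. This proves \eqref{positive}.

If some pair of $B$ had $w_i\ne w_j$, then \eqref{entry} and \eqref{positive} would give
$$
\prod_{(i,j)\in B}|h_{ij}(\gamma_n)|=O(e^{-cT_n})
$$
for some $c>0$, against Lemma \ref{minimal}. Every pair of $B$ therefore satisfies $w_i=w_j$, and so
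$$
\kappa(i,j)=w_i(\tau-\sigma)\le w_1(\tau-\sigma)<w_1\tau-w_l\sigma=\kappa(1,l).
$$
But $h_{1l}$ is nonzero on $U$, so $(1,l)$ can be exchanged for some pair of $B$ to give another base. This increases $\kappa(B)$, a contradiction.

We now turn to general weights. Let $k$ be such that $w_k>w_{k+1}$. The hypotheses are inherited by $\wedge^kg$ and $\wedge^k\gamma_n$, with the weights $\sum_{i\in I}w_i$, $|I|=k$. The largest of these is attained only at $I=\{1,\dots,k\}$. By the first step, for large $n$, the leftmost minor is the only nonzero maximal minor of the matrix formed by the first $k$ rows of $g\gamma_ng^{-1}$. Since this matrix has rank $k$, its last $m-k$ columns vanish. This holds for every such $k$, so $g\gamma_ng^{-1}$ is block triangular.
\end{proof}

\section{Best approximations and diagonal flows}

Until the proof of Theorem \ref{flow}, we are in the case \eqref{dani}, with $\theta$ algebraic. The only nontrivial member of the flag of $g$ is the line spanned by $\xi=(1,\theta)$.

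A classical consequence of Theorem S is that $\|q\theta-p\|\gg_\delta q^{-1/d-\delta}$ for all $(q,p)\in\Z^{d+1}$ with $q\ge1$ and all $\delta>0$ \cite[Chapter VI]{Sc}. The first minimum of the unimodular lattice $D_tg\Z^m$ is thus $\gg_\delta e^{-\delta t}$. By Minkowski's second theorem, this lattice has a basis of size $e^{o(t)}$. Hence $g$ is tempered.

Put $\tau_k=\log q_k$ and $r_k=\|q_k\theta-p_k\|$. Dirichlet's theorem gives $r_k\ll q_k^{-1/d}$, that is, $\|D_{\tau_k}gx_k\|\ll1$. We also use an observation from \cite{La}. Among $2^m+1$ consecutive best approximations, two are congruent modulo $2$, say $x_i$ and $x_j$ with $i<j$. The integer vector $(x_j-x_i)/2$ has error less than $r_i$, which forces $q_j>3q_i$. Therefore, \emph{if $(a_k)$ is bounded}, there are $c_1,c_2>0$ such that
\begin{equation}\label{growth}
c_1(j-i)-c_2\le\tau_j-\tau_i\le c_2(j-i)\qquad(i\le j),
\end{equation}
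and consequently
\begin{equation}\label{size}
\|D_{\tau_k}gx_l\|\ll e^{c_2|k-l|}\qquad(k,l\ge0).
\end{equation}

Consecutive best approximations need not be independent. The next lemma limits this phenomenon.

\begin{lemm}\label{span}
Assume that $(a_k)$ is bounded, and let $C,\delta>0$. For $n$ large enough and every $k\le Cn$, the vectors $x_l$, $k\le l\le k+\delta n$, span $\R^m$.
\end{lemm}

\begin{proof}
Suppose that they do not, and let $\eta>0$ be a small constant. Let $I_0$ be an interval of $\lfloor\delta n\rfloor$ of these indices. For $0\le\nu<d$, let $I_{\nu+1}\subset I_\nu$ be an interval of $\lfloor\eta^{\nu+1}\delta n\rfloor$ indices whose vectors span a space of least possible dimension. The $d+1$ dimensions so obtained are nonincreasing and lie between $1$ and $d$, so two consecutive ones are equal. We thus find an interval $I=I_\nu$ of $L\gg_{\eta,\delta} n$ indices, all of whose subintervals of length $|I_{\nu+1}|=\eta L+O(1)$ span the same space $W$, of dimension $r\le d$.

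Let $y$ be the exterior product of a basis of $W\cap\Z^m$, and put $y(t)=(\wedge^rD_tg)y$. Let $t'<t''$ be the values of $\tau_l$ at the two ends of $I$. Near each end we can choose $r$ independent vectors $x_l$, and their exterior product is a nonzero integer multiple of $y$. By \eqref{size},
$$
\max(\|y(t')\|,\|y(t'')\|)\ll e^{dc_2\eta L}.
$$
Each coordinate of $y(t)$ is a constant times $e^{\lambda t}$, where $\lambda$ is $r/d$ or $(r-1)/d-1$. In both cases $|\lambda|\ge1/d$. At $t=(t'+t'')/2$ we deduce from \eqref{growth} that
$$
\|y(t)\|\ll e^{dc_2\eta L-c_1L/(2d)}.
$$
For $\eta<c_1/(2d^2c_2)$, this is exponentially small in $n$. However, $t=O(n)$ and $g$ is tempered, so $\|y(t)\|\ge e^{-o(n)}$. This is impossible for large $n$.
\end{proof}

We can now prove our main result.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $p(\theta,n)\le Cn$ for infinitely many $n$, to which we restrict ourselves. Then $(a_k)$ is bounded, and two indices $i<j\le Cn$ are $n$-similar, through a matrix $\gamma$.

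Let $\nu$ be the least positive integer with $\nu(j-i)\ge n/2$. Replacing $\gamma$ by $\gamma^\nu$ and $j$ by $i+\nu(j-i)$, we obtain
$$
i+n/2\le j\le(C+1)n,\qquad\gamma x_{i+u}=x_{j+u}\quad(0\le u\le n/2).
$$
For $u\in\{0,v\}$, where $v=\lfloor n/4\rfloor$, put
$$
X_u=D_{\tau_{j+u}}\,g\gamma g^{-1}D_{-\tau_{i+u}} .
$$
Let $0<\delta<1/4$. For $0\le l\le\delta n$, the matrix $X_u$ sends $D_{\tau_{i+u}}gx_{i+u+l}$ to $D_{\tau_{j+u}}gx_{j+u+l}$. By \eqref{size}, all these vectors have norm $O(e^{c_2\delta n})$. By Lemma \ref{span}, $m$ vectors of the first family are independent, and their determinant is a nonzero integer. Cramer's rule gives $\|X_u\|\ll e^{mc_2\delta n}$. As $\delta$ is arbitrary and $\det X_u=\pm1$,
\begin{equation}\label{Xu}
\|X_u\|\le e^{o(n)},\qquad\|X_u^{-1}\|\le e^{o(n)} .
\end{equation}

Put $s=\tau_i$, $t=\tau_j$, $\ell=\tau_{i+v}-s$ and $\ell'=\tau_{j+v}-t$. We have $D_{\ell'}=X_vD_\ell X_0^{-1}$, and comparing norms yields $\ell'=\ell+o(n)$. Hence
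$$
\|D_{t+\ell}\,g\gamma g^{-1}D_{-s-\ell}\|=\|D_{\ell-\ell'}X_v\|\le e^{o(n)} .
$$
By \eqref{growth}, $\ell\gg n$ and $s\le t\ll n$. Proposition \ref{closing} therefore applies, and for large $n$ we have $\gamma\xi=\lambda\xi$ for some real $\lambda$.

The matrix $g\gamma g^{-1}$ is then block triangular, with diagonal blocks $h'$, of size $d$, and $\lambda$. The diagonal blocks of $X_0$ are $e^{(t-s)/d}h'$ and $e^{-(t-s)}\lambda$. Since $t-s\gg n$, it follows from \eqref{Xu} that $\|h'\|<1<|\lambda|$ for large $n$. So $\lambda$ is a simple eigenvalue of $\gamma$, and the eigenvector $\xi=(1,\theta)$ has its coordinates in $\Q(\lambda)$. This field has degree at most $d+1$, hence it equals $\Q+\Q\theta_1+\dots+\Q\theta_d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{auto}]
If the blocks of length $n$ at $i$ and $j$ coincide, then $i$ and $j$ are $n$-similar through $B_jB_i^{-1}$. Sturmian words have complexity $n+1$, and automatic words have complexity $O(n)$ \cite{Co}.
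\end{proof}

\begin{proof}[Proof of Theorem \ref{flow}]
Suppose that $N(T)\le CT$ for arbitrarily large $T$. The finiteness of $N(T)$ provides matrices $M_t\in\GL_m(\Z)$ such that $D_tgM_t$ is bounded. In particular, $g$ is tempered.

Let $K$ be a large constant. Among the times $0,K,\dots,\lfloor CT\rfloor K$, two are $T$-close, say $s<t$, through a matrix $\gamma$. By Proposition \ref{closing}, $h=g\gamma g^{-1}$ is block triangular when $T$ is large. As $D_thD_{-s}\in\Omega$, the eigenvalues of the diagonal block of $h$ of weight $w$ have modulus $e^{-w(t-s)+O(1)}$, where the constant depends only on $\Omega$. Since $t-s\ge K$, the diagonal blocks have disjoint spectra if $K$ is large enough.

Fix such a $\gamma$. There is a block triangular matrix $z$, with identity diagonal blocks, such that $H=zhz^{-1}$ is block diagonal. Every $D_u$ is a polynomial in $H$, and $Z_t=D_tzD_{-t}$ tends to the identity as $t\to\infty$. The matrices $C_t=D_tzgM_t$ stay in a compact subset of $\GL_m(\R)$. Hence the integer matrices
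$$
M_t^{-1}\gamma M_t=C_t^{-1}HC_t
$$
take finitely many values.

Divide the large times into finitely many sets, on each of which $C_t^{-1}HC_t$ is constant and $C_t$ has small oscillation. For $s,t$ in the same set, $y=C_tC_s^{-1}$ is close to the identity. It commutes with $H$, and therefore with every $D_u$. It follows that, for all $u\ge0$,
$$
D_{t+u}\,gM_tM_s^{-1}g^{-1}D_{-s-u}=Z_{t+u}^{-1}\,y\,Z_{s+u}\in\Omega .
$$
The remaining times are covered by finitely many short intervals, on which the identity matrix serves as $\gamma$. Thus $N(T)$ is bounded.

In the case \eqref{dani}, if $N(T)$ is bounded, we have just found an integer matrix having $\xi$ as an eigenvector for a simple eigenvalue. As before, the coordinates of $\xi$ span a field. Conversely, assume that they do. Then $\theta$ is badly approximable \cite[Chapter II]{Sc}, so the trajectory is bounded \cite{Da}. Multiplication by a suitable primitive element of the field gives an integer matrix $\gamma$ having $\xi$ as an eigenvector for a simple eigenvalue. The two preceding paragraphs use nothing more.
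\end{proof}

\section{Products of matrices and the Jacobi--Perron algorithm}

\begin{proof}[Proof of Theorem \ref{flag}]
We use the deterministic form of Oseledets' theorem \cite[Proposition 1.3]{Ru}. For a regular word, $(M_kM_k^{\mathsf T})^{1/2k}$ converges to a positive definite matrix $\Lambda$, and $\|M_k^{\mathsf T}v\|^{1/k}\to\mu$ for every eigenvector $v$ of $\Lambda$ with eigenvalue $\mu$. It follows that $\Lambda^{-k}M_k$, which has determinant $\pm1$, and its inverse have norm at most $e^{o(k)}$.

Choose weights $w$ and an orthogonal matrix $g_0$ with $g_0\Lambda^{-1}g_0^{-1}=D_1$. Then $\|D_kg_0M_k\|\le e^{o(k)}$, and $F$ is the flag of $g_0$. By assumption, $F$ is also the flag of a matrix $g$ with real algebraic entries. As $gg_0^{-1}$ is block triangular, $D_tgg_0^{-1}D_{-t}$ is bounded for $t\ge0$. Hence $\|D_kgM_k\|\le e^{o(k)}$, and $g$ is tempered.

There is a constant $C$ such that, for infinitely many $n$, the same block of length $n$ follows two positions $i<j\le Cn$. Then $\gamma=M_jM_i^{-1}$ equals $M_{j+u}M_{i+u}^{-1}$ for every integer $u$ with $0\le u\le n$, and
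$$
D_{j+u}\,g\gamma g^{-1}D_{-i-u}=(D_{j+u}gM_{j+u})(D_{i+u}gM_{i+u})^{-1}
$$
has norm at most $e^{o(n)}$. Proposition \ref{closing} gives $\gamma F=F$ for large $n$.
\end{proof}

For the Jacobi--Perron algorithm, put
$$
A_k=\begin{pmatrix}0&0&1\\1&0&b_k\\0&1&c_k\end{pmatrix},\qquad M_k=A_1\cdots A_k,\qquad\xi=(1,\alpha,\beta)^{\mathsf T}.
$$
The vector $\xi_k=M_k^{-1}\xi$ is a positive multiple of $(1,\alpha_{k+1},\beta_{k+1})^{\mathsf T}$. We need the theorem of Paley and Ursell \cite{PU}: \emph{the columns of $M_k$ stay at bounded distance from the line $\R\xi$.}

\begin{proof}[Proof of Theorem \ref{jp}]
Since $b_k\ge0$ and $c_k\ge1$, every $A_k$ dominates the same primitive matrix. As the alphabet is finite, the entries of a long product of consecutive $A_k$ are all comparable to its norm. Thus $\|\xi_k\|\asymp\|M_k\|^{-1}$, and the norm of such products is multiplicative up to bounded factors. For every $L$, averaging over the $L$ ways of cutting $M_k$ into blocks of length $L$ gives
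$$
\log\|M_k\|=\frac1L\sum_{i<k}\log\|A_{i+1}\cdots A_{i+L}\|+O(k/L+L).
$$
Blocks have frequencies, so $k^{-1}\log\|M_k\|$ has a limit, which is positive.

By assumption, there is $\rho>5/2$ such that, for infinitely many $k$, we have $A_{k+u}=A_u$ for $1\le u\le\ell$, where $\ell\ge(\rho-1)k$. For these $k$, put $\gamma=M_k^{-1}$ and $H=\|M_k\|$. Then $\gamma\xi=M_\ell\,\xi_{k+\ell}$. By the theorem of Paley and Ursell, the distance from this vector to $\R\xi$ is $O(\|M_{k+\ell}\|^{-1})$, and the $2\times2$ minors of $M_k$ are $O(H)$. After decreasing $\rho>5/2$ slightly, we get
\begin{equation}\label{three}
\|\gamma\|\ll H,\qquad\|\gamma\xi\|\asymp H^{-1},\qquad0<\|\gamma\xi\wedge\xi\|\ll H^{-\rho}.
\end{equation}
The last vector is nonzero because the expansion is aperiodic.

Assume that $\alpha$ and $\beta$ are algebraic. Let $U$ be a minimal subspace for the matrices $\gamma$, of dimension $r\le9$, and let $E$ be the real span of $U\xi$. By \eqref{three}, $E$ contains $\xi$ and has dimension $e\in\{2,3\}$. Write $X\xi=(y_0,y_1,y_2)$. The form $y_0$ and $e-1$ of the two forms $y_1-\alpha y_0$, $y_2-\beta y_0$ are independent linear forms in $X\in U\otimes\R$. Complete them with $r-e$ entries of $X$. At $\gamma$, the product of these $r$ forms is
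$$
O\bigl(H^{-1-(e-1)\rho+r-e}\bigr).
$$
The exponent is at most $5-2\rho$ if $e=3$, and at most $2-\rho$ if $e=2$ and $r\le5$. Lemma \ref{minimal} excludes both cases. Hence $e=2$ and $r\ge6$.

Let $\varphi=(\varphi_0,\varphi_1,\varphi_2)$ be a linear form with kernel $E$, one of whose coefficients is $1$. Since $\varphi X\xi=0$ on $U$, the nine numbers $\varphi_i$, $\varphi_i\alpha$, $\varphi_i\beta$ span a $\Q$-vector space of dimension at most $9-r\le3$. This space contains $S=\Q+\Q\alpha+\Q\beta$, so it equals $S$, and $\varphi_iS\subset S$ for all $i$. As $\varphi\xi=0$, some $\varphi_i$ is irrational. Then $S$ is a vector space over $\Q(\varphi_i)$, and therefore a cubic field.

A nonzero coordinate of $\gamma\xi\wedge\xi$ is now an element of $S$ with bounded denominator, whose conjugates are $O(H)$. Taking its norm gives $1\ll H^{2-\rho}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sturm}]
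Sturmian words are aperiodic and their blocks have frequencies. A characteristic Sturmian word has initial critical exponent at least $(3+\sqrt5)/2$ \cite{BHZ}, and this exceeds $5/2$.
\end{proof}

\section{Comments}

We close with some remarks on the method and its limits.

\begin{rem}
For $m=2$, the forms $h_{ij}$ are essentially the four linear forms used by Bugeaud \cite{Bu}, who then analyses the exceptional subspaces directly. In higher dimension, inequality \eqref{positive} and the exchange argument take the place of this analysis. Attaching a maximal weight to each rational subspace goes back to Faltings and W\"ustholz \cite{FW}. Its interpretation through diagonal flows is developed by Breuillard and de Saxc\'e \cite{BS}.
\end{rem}

\begin{rem}
Theorem \ref{main} is ineffective. It does not decide whether a vector such as $(\sqrt2,\sqrt3)$ is badly approximable.
\end{rem}

\begin{rem}
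We do not obtain a full analogue of Theorem B for the Jacobi--Perron algorithm. Its Oseledets flag consists of the line $\R\xi$ and, when the last two Lyapunov exponents differ, of a plane. For an aperiodic linearly recurrent expansion, Theorem \ref{flag} shows only that this flag is not algebraic. Our lack of information on the plane is what forces the threshold $5/2$ in Theorem \ref{jp}. The following case, for example, escapes our argument.

\medskip
\noindent{\bf\itshape Problem.} --- {\it Show that a pair whose Jacobi--Perron expansion is the Thue--Morse word has a transcendental coordinate.}
\end{rem}

\end{document}
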